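\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\deq}{\stackrel{\scriptscriptstyle\triangle}{=}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\Bin}{\operatorname{Bin}}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\F{\mathbb F}

\begin{document}
\title{A note on the Erd\H{o}s--Hanani problem\\ with growing parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A partial $(n,k,t)$-Steiner system is a family of $k$-subsets of an $n$-set in which no
$t$-set is covered twice. For fixed $k$ and $t$, the R\"odl nibble and the random greedy
algorithm produce such systems covering almost all $t$-sets, as conjectured by Erd\H{o}s and Hanani.
In this note we prove that the conjecture holds uniformly for all $t<k\le n^{c/\log\log n}$.
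When $t$ is about $k/2$, this lowers the number of points required from
doubly exponential in $k$ to $k^{O(\log\log k)}$.
\end{abstract}

\section{Introduction}

We study packings of $t$-sets by $k$-sets when $t$ and $k$ both grow with the size of the ground set.
For $t<k\le n$, a family of $k$-subsets of $[n]$ is a {\em partial $(n,k,t)$-Steiner system} if no $t$-set lies in two
of its members. Write $S(n,k,t)$ for the largest size of such a family, so that
\[ \sigma(n,k,t) \deq S(n,k,t)\binom kt\Big/\binom nt \le 1 \]
is the largest proportion of $t$-sets that can be covered. Equivalently, $S(n,k,t)$ is the maximum
size of a binary code of length $n$, constant weight $k$ and minimum distance at least $2(k-t+1)$.
The question is for which parameters the volume bound is asymptotically attained, that is,
\begin{equation}
\label{eq:eh}
\sigma(n,k,t) = 1-o(1) \qquad\mbox{as } n\to\infty\,.
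\end{equation}

Erd\H{o}s and Hanani~\cite{EH} conjectured~\eqref{eq:eh} for fixed $k$ and $t$, and R\"odl~\cite{Rodl} introduced the nibble
in order to prove it. Spencer~\cite{Spencer} and R\"odl and Thoma~\cite{RT} then showed that it suffices to choose the
$k$-sets one at a time by the random greedy algorithm. For triples, Bohman, Frieze and Lubetzky bounded the number
of pairs that this algorithm leaves uncovered by $O(n^{7/4}\log^{5/4}n)$ in~\cite{BFL1}, and showed in~\cite{BFL2} that it is typically
$n^{3/2+o(1)}$. Joos and K\"uhn~\cite{JK} found the exponent for all fixed $k$ and $t$. The leading constant was recently
determined in~\cite{OAI} for triples and by Keevash~\cite{K3} in general. Together with the existence of
designs~\cite{K1}, these results give a rather complete picture for fixed parameters.

Far less is known when the parameters grow. If the uncovered $t$-sets resemble a random family of density $p$, then each
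of them lies in about $\binom{n-t}{k-t}p^{\binom kt-1}$ available $k$-sets (compare~\cite{BB}). One therefore expects the nibble and the random greedy
algorithm to reach $p=o(1)$ only when
\[ \binom kt = o\big((k-t)\log n\big)\,. \]
For $t=\lfloor k/2\rfloor$ this means $k=O(\log\log n)$. The explicit threshold for the existence of designs in~\cite{K2} is also at least doubly
exponential in $k$ in this case.

Algebraic constructions allow much larger $k$, but they are efficient only at the two ends of the range of $t$ (see Kuzjurin~\cite{Kuz1} for
the problem with growing parameters). When $k=o(\sqrt n)$, graphs of polynomials of degree less than $t$ on $k$ evaluation points cover a proportion
$(1+o(1))\prod_{i<t}(1-i/k)$ of the $t$-sets for suitable $n$. This tends to $1$ if $t=o(\sqrt k)$, and it is exponentially small in $k$ if $t=\lfloor k/2\rfloor$.
When $k-t$ is fixed and $k=o(n)$, the construction of Graham and Sloane~\cite{GS} covers a proportion $(1+o(1))/(k-t)!$, which settles the case $t=k-1$.
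For $t=\lfloor k/2\rfloor$ we know of no published proof of~\eqref{eq:eh} beyond $k=O(\log\log n)$.

The standard obstruction, due to Johnson~\cite{Johnson}, appears only at $k\approx\sqrt n$. Passing to the members that contain a most popular $(t-2)$-set gives
$\sigma(n,k,t)\le\sigma(n-t+2,k-t+2,2)$. Also, $b$ sets of size $\ell$ that meet pairwise in at most one point occupy at least $b\ell-\binom b2$ points,
so $S(m,\ell,2)\le 2m/\ell$ for $\ell\ge2\sqrt m$. Hence $\sigma(n,k,t)\to0$ if $2\le t\le k/2$ and $4\sqrt n\le k=o(n)$.

In this note we close the gap between $\log\log n$ and $\sqrt n$ up to a factor of order $\log\log n$ in the exponent, with no restriction on $t$.
\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ such that
\[ S(n,k,t) = (1-o(1))\binom nt\Big/\binom kt \]
as $n\to\infty$, uniformly over all integers $1\le t<k\le n^{c/\log\log n}$.
\end{theorem}
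\noindent
In particular, for weights up to $n^{c/\log\log n}$ the maximum size of a constant weight code is determined asymptotically for every minimum distance.

The greedy algorithm uses blocks of the correct size and gradually increases the number of covered $t$-sets. Our process
covers almost every $t$-set exactly once from the outset, and gradually corrects the sizes of the blocks. Its ingredients are classical:
transversal designs built from polynomials~\cite{Bush}, and the operations of truncating such designs and substituting them into
blocks, as in Wilson~\cite{Wilson}. The closest precedent is due to Gordon, Kuperberg, Patashnik and Spencer~\cite{GKPS}, who restrict a finite geometry
to a random set of points and so obtain blocks of random sizes. Their construction, like the explicit one in~\cite{Kuz2}, relies on R\"odl's theorem
for the small designs from which it is assembled. What we add is to repeat the truncation, choosing the field separately for each block according to its current size.
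This makes the sizes self-correcting, and no nibble is needed, even for fixed $k$ and $t$.

\section{Evolution of the block sizes in detail}

We first describe the process and the one random variable that we follow. From now on $2\le t<k$ and
\[ d \deq k-t\,. \]
(The case $t=1$ of Theorem~\ref{thm:main} is trivial.) Logarithms are natural, and implied constants are absolute unless indicated otherwise.

Fix a prime $N>k$ and let $A=\{0,1,\dots,N-1\}$. After $i$ rounds our points are the words in $A^{i+1}$. The first letter of a word $u$ is its {\em column}
$c(u)$, and a set of words is {\em transversal} if its members have distinct columns. The process maintains a family $\cB(i)$ of transversal subsets of $A^{i+1}$,
called blocks. We start from $\cB(0)=\{A\}$.

In round $i$ we treat each block $B\in\cB(i-1)$ as follows. Take a prime $q\ge N$, given by a rule that depends only on $i$ and $|B|$, and regard $A$ as a subset of $\F_q$.
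Choose fresh independent uniform shifts $\xi_u\in\F_q$ for $u\in B$. For each polynomial $f$ over $\F_q$ of degree less than $t$ put
\[ B_f \deq \big\{ (u,a)\in B\times A \,:\, f(c(u)) = a+\xi_u \big\}\,. \]
The family $\cB(i)$ consists of all the sets $B_f$ that have at least $t$ points. A word of $B$ has at most one extension in $B_f$, so these sets are transversal.

\begin{lemma}
\label{lem:step}
Every transversal $t$-set $T\subseteq A^{i+1}$ lies in exactly one block of $\cB(i)$. Suppose that $i\ge1$, let $T'$ be obtained by deleting the last letter
of each word of $T$, and let $B\in\cB(i-1)$ be the block containing $T'$, with associated prime $q$. Given the first $i-1$ rounds, the size of the block containing $T$ is distributed as
\[ t+\Bin\big(|B|-t,\ N/q\big)\,. \]
\end{lemma}
\begin{proof}
The first assertion is clear for $i=0$, and we use induction. A block containing $T$ must arise from a block containing $T'$, and hence from $B$.
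Now $T\subseteq B_f$ if and only if $f(c(u))=a+\xi_u$ for each $(u,a)\in T$. These conditions prescribe the values of $f$ at $t$ distinct elements of $\F_q$,
so exactly one $f$ satisfies them.

This polynomial is determined by the shifts $\xi_u$ with $u\in T'$; condition on these too. A word $u\in B\setminus T'$ has an extension in $B_f$ if and only if
$f(c(u))-\xi_u\in A$. These events are independent and each has probability $N/q$.
\end{proof}

Run the process for $R$ rounds and fix a transversal $t$-set $T\subseteq A^{R+1}$. Let $B(i)\in\cB(i)$ be the block that contains the prefixes of length $i+1$ of the words of $T$.
The variable we track is the {\em surplus}
\[ X(i) \deq |B(i)|-k\,. \]
By Lemma~\ref{lem:step} this is a nonincreasing Markov chain with $X(0)=N-k$ and $X(i)\ge -d$. If a round begins with surplus $x$, then the surplus drops by
\begin{equation}
\label{eq:step}
Z\sim\Bin\big(d+x,\ 1-N/q\big)\,.
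\end{equation}
The law of the chain is the same for each of the $\tau\deq\binom Nt N^{Rt}$ choices of $T$. Counting the pairs $T\subseteq B$ therefore gives, for every $x\ge-d$,
\begin{equation}
\label{eq:count}
\E\,\big|\{B\in\cB(R) : |B|=k+x\}\big| = \tau\,\P\big(X(R)=x\big)\Big/\binom{k+x}{t}\,.
\end{equation}

So the task is to steer $X$ to $0$. The quantity $\binom kt$, which limits the nibble, does not appear in~\eqref{eq:step}.
By choosing $q$ we can give $Z$ almost any mean we like, and $q=N$ leaves the surplus unchanged.
The only danger is to overshoot, since a block that has become too small cannot be repaired.
When the mean of $Z$ is close to $x$ its standard deviation is at most about $\sqrt x$, so one round can safely replace $x$ by a power of $x$ with exponent less than $1$.
We thus expect the surplus to become small after $O(\log\log d)$ rounds, after which we remove the last few points slowly.

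Our main result makes this quantitative, and also treats coverings. Let $M(n,k,t)$ be the least number of $k$-subsets of $[n]$ that together cover every $t$-set.

\begin{theorem}
\label{thm:detail}
There is an absolute constant $C$ such that the following hold for all $2\le t<k$, $0<\eps\le\frac12$ and $0<\gamma\le1$, where $d=k-t$.
\begin{enumerate}
\item[(a)] If $n\ge (k/\eps)^{C\left(\log\log(d+2)+\eps^{-1}\log(1/\eps)\right)}$ then $\sigma(n,k,t)\ge1-\eps$.
\item[(b)] If $n\ge k^{C\log(2/\gamma)}$ then $\sigma(n,k,t)\ge k^{-\gamma}/C$. If in addition $t\le k^{1-\gamma}$ then $\sigma(n,k,t)\ge1-Ck^{-\gamma/4}$.
\item[(c)] If $n\ge\exp\big(C\frac{k}{d\eps}\log^2(k/\eps)\big)$ then $M(n,k,t)\le(1+\eps)\binom nt/\binom kt$.
\end{enumerate}
\end{theorem}

Part (a) implies Theorem~\ref{thm:main} with $c=1/(2C)$. Indeed, for fixed $\eps$ and $k\le n^{c/\log\log n}$, the logarithm of the threshold in (a) is at most
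\[ C\left(\frac{c\log n}{\log\log n}+O_\eps(1)\right)\big(\log\log n+O_\eps(1)\big) = \left(\tfrac12+o(1)\right)\log n\,. \]

We end this section with some further consequences and the limits of the result. For fixed $d$, part (a) gives
$S(n,k,k-d)=(1+o(1))\,d!\binom nk/n^d$ whenever $k=n^{o(1)}$, which improves the Graham--Sloane bound by the full factor $d!$.
Part (b) concerns polynomial $n$. There it determines $S(n,k,t)$ for every $t$ up to an arbitrarily small power of $k$,
and for growing $k$ it extends~\eqref{eq:eh} from $t=o(\sqrt k)$ to $t\le k^{1-\gamma}$. Part (c) gives the covering form of the Erd\H{o}s--Hanani conjecture
for $k=\exp(o(\sqrt{\log n}))$ when $t/k$ is bounded away from $1$.

We do not know whether~\eqref{eq:eh} holds for all $t<k\le n^c$, or whether the factor $k/d$ in (c) is needed.
For fixed $k$ and $t$ our error term is much weaker than the one given by the nibble; the gain is in the range of the parameters.

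\section{Proof of Theorem~\ref{thm:detail}}

The proof is organized as follows. We first fit the process to a ground set of size $n$ and reduce the packing bounds to statements about $X(R)$.
We then analyze three kinds of rounds: an opening round, which brings the surplus below a level $2L$ that does not depend on $n$;
{\em fast} rounds, which bring it below a level $s$; and {\em slow} rounds, each of which removes about a $\theta$-fraction of it on average.
The three parts of the theorem follow by combining these rounds in different ways.

It is enough to prove (a) and (c) with $O(\eps)$ in place of $\eps$ in the conclusion, as rescaling $\eps$ only changes $C$.
In (b) we put $\eps=1/k$. There we may also assume that $\gamma\ge1/\log k$: for smaller $\gamma$ the first bound follows from the case $\gamma=1/\log k$ and the second
is trivial, once $C$ is increased.

We use one fact about primes, a consequence of Ingham's theorem~\cite{Ingham}: for every sufficiently large real $x$ there is a prime in $[x,x+x^{2/3}]$.
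Put $\nu=n^{1/(R+1)}$, and choose the prime $N$ in $[\nu-\nu^{2/3},\nu]$ for (a) and (b), and in $[\nu,\nu+\nu^{2/3}]$ for (c).

The parameters $L\ge4d$, $s\ge2^{20}$, $0<\theta\le1/300$ and $R$ are specified at the end of the proof. (A part that does not use $s$ or $\theta$ takes $s=2^{20}$ or $\theta=1/300$.)
They do not depend on $n$ or $C$, and each of $L$, $s$, $1/\theta$ and $R$ is at most $(k/\eps)^{O(1)}$. In each part the hypothesis on $n$ will imply $\nu\ge(k/\eps)^{C'}$,
where $C'$ can be made as large as we wish by increasing $C$. So we may assume that $\nu$ exceeds any given absolute constant and that
\begin{equation}
\label{eq:large}
N\ge k+L\,,\qquad \eta\deq\frac{3L}{N^{1/3}}\le\min\left\{\theta,\frac1{20\sqrt s}\right\},\qquad \frac{2(R+1)k^3}{\nu^{1/3}}\le\eps\,.
\end{equation}

For integers $x\ge-d$ let $g(x)=\binom kt/\binom{k+x}t$. If $x\ge0$ then $g(x)$ is the probability that a random $t$-subset of a $(k+x)$-set avoids $x$ given points.
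If $1\le j\le d$ then $g(-j)=\binom kj/\binom dj\le(ek/j)^j/(d/j)^j$. Thus
\begin{equation}
\label{eq:g}
g(x)\ge1-xt/k \quad\mbox{for } x\ge0\,,\qquad g(x)\le(ek/d)^{-x}\quad\mbox{for } x\le0\,.
\end{equation}

In (a) and (b) we have $N^{R+1}\le n$, so we can view $A^{R+1}$ as a subset of $[n]$. By~\eqref{eq:large},
\[ \tau\ge\left(1-\frac{t^2}N\right)\frac{N^{(R+1)t}}{t!}\ge\left(1-\frac{t^2}N\right)\left(1-\nu^{-1/3}\right)^{(R+1)t}\binom nt\ge(1-\eps)\binom nt\,. \]
Choose one $k$-subset from each block of $\cB(R)$ that has at least $k$ points. All $t$-subsets of a block are transversal, so by Lemma~\ref{lem:step} the chosen sets
form a partial $(n,k,t)$-Steiner system. Computing its expected size from~\eqref{eq:count}, we get
\begin{equation}
\label{eq:pack}
\sigma(n,k,t)\ge(1-\eps)\,\E\big[g(X(R))\,1_{X(R)\ge0}\big]\ge(1-\eps)\,\P\big(X(R)=0\big)\,.
\end{equation}

Next we explain how the primes are chosen. For $0<z\le y$, the least prime $q\ge Ny/z$ is at least $N$ and at most $(1+N^{-1/3})Ny/z$. Hence
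\begin{equation}
\label{eq:steer}
\big(1-N^{-1/3}\big)z\le yN/q\le z\,.
\end{equation}
In the opening round we take $y=N-t$ and $z=L$. Then $d+X(1)$ is binomial with mean in $[L/2,L]$. By Chernoff's inequality it lies between half and twice its mean
with probability at least $1-2e^{-L/16}$. As $L\ge4d$, it follows that
\begin{equation}
\label{eq:open}
\P\big(0\le X(1)\le2L\big)\ge1-2e^{-L/16}\,.
\end{equation}

In every later round, a block with surplus $x\le0$ or $x>2L$ {\em rests}, meaning that we take $q=N$. For a block with $1\le x\le2L$ and a number $0\le\mu\le x$,
to {\em aim at a loss of $\mu$} is to apply~\eqref{eq:steer} with $y=d+x$ and $z=y-\mu$. Since $0<z\le3L$, the loss $Z$ in~\eqref{eq:step} then satisfies
\begin{equation}
\label{eq:aim}
\mu\le\E Z\le\mu+\eta\,.
\end{equation}

In a fast round we aim at a loss of $x-x^{3/4}$ if $s<x\le 2L$, and otherwise the block rests.

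\begin{lemma}
\label{lem:fast}
Let $r\ge0$ be an integer with $e^{r/5}\ge\log(2L)/\log s$. Starting from any surplus in $[0,2L]$, after $r$ fast rounds the surplus lies in $[0,s]$
with probability at least $1-6s^{-1/2}$.
\end{lemma}
\begin{proof}
Consider a round that begins at $x>s$. By~\eqref{eq:aim} the new surplus $x-Z$ has mean in $[x^{3/4}-1,x^{3/4}]$, and its variance is at most $\E Z\le x$.
Say that the round {\em fails} if the new surplus differs from its mean by more than $x^{3/4}/2$. By Chebyshev's inequality this has probability at most $4x^{-1/2}$.
If the round does not fail then, as $x\ge2^{20}$,
\[ 0\le x-Z\le2x^{3/4}\le x^{4/5}\le x/16\,. \]
Until the first failure, the values $x>s$ at which successive rounds begin therefore decrease by a factor of at least $16$ each time. Along every trajectory
the conditional probabilities of a first failure thus sum to at most $4s^{-1/2}(1+\frac14+\frac1{16}+\cdots)\le6s^{-1/2}$. If no round fails, then the final surplus
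is nonnegative and at most $\max\{s,(2L)^{(4/5)^r}\}$. This maximum equals $s$ because $4/5<e^{-1/5}$.
\end{proof}

In a slow round we aim at a loss of $\theta x$ whenever $1\le x\le2L$. The parameter $\Lambda$ in the next lemma is needed only for coverings.

\begin{lemma}
\label{lem:slow}
Let $\Lambda\ge1$ and $\theta\le1/(300\Lambda)$. Let $X$ be the surplus after $h$ slow rounds, starting from $x_0\in[0,2L]$. Then
\[ \P(X>0)\le x_0\,e^{-\theta h/2} \qquad\mbox{and}\qquad \E\big[\Lambda^{-X}1_{X<0}\big]\le300\Lambda\theta\,. \]
\end{lemma}
\begin{proof}
Consider a round that begins at $x\ge1$. By~\eqref{eq:large} and~\eqref{eq:aim} we have $\theta x\le\E Z\le2\theta x$. As $Z$ is binomial, for every integer $j\ge x$,
\begin{equation}
\label{eq:tail}
\P(Z\ge j)\le\frac{(\E Z)^j}{j!}\le\left(\frac{2e\theta x}j\right)^j\le(6\theta)^j\,.
\end{equation}
In particular $\E(Z-x)^+\le\sum_{j\ge2}(6\theta)^j\le72\theta^2\le\theta x/2$, and so
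\[ \E(x-Z)^+ = x-\E Z+\E(Z-x)^+\le(1-\theta/2)x\,. \]
Iterating gives $\E X^+\le x_0e^{-\theta h/2}$, which proves the first bound.

For the second bound, \eqref{eq:tail} shows that a round beginning at $x\ge1$ has
\[ \E\big[\Lambda^{Z-x}1_{Z>x}\big]\le\sum_{j\ge1}\Lambda^j(6\theta)^{x+j}\le12\Lambda\theta\,(6\theta)^x\,. \]
Such a round leaves the state $x$ for good with probability $\P(Z\ge1)\ge1-e^{-\theta}\ge\theta/2$. The expected number of rounds that begin at $x$ is therefore at most $2/\theta$.
Since the surplus never changes once it is negative,
\[ \E\big[\Lambda^{-X}1_{X<0}\big]\le\sum_{x\ge1}\frac2\theta\cdot12\Lambda\theta\,(6\theta)^x\le300\Lambda\theta\,. \qedhere \]
\end{proof}

We can now prove (a). Set
\[ L=4d+16/\eps\,,\qquad s=2^{20}\eps^{-2}\,,\qquad\theta=\eps/300\,, \]
and follow the opening round by $r=\lceil5\log(1+\log d)\rceil$ fast rounds and then $h=\lceil2\theta^{-1}\log(s/\eps)\rceil$ slow rounds. Here
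\[ R+1=r+h+2=O\big(\log\log(d+2)+\eps^{-1}\log(1/\eps)\big)\,, \]
so the hypothesis on $n$ gives $\nu\ge(k/\eps)^{C'}$. As $2L\le ds$ we have $\log(2L)/\log s\le1+\log d$, so Lemma~\ref{lem:fast} applies.
Combining it with~\eqref{eq:open} and with Lemma~\ref{lem:slow} for $\Lambda=1$, we obtain
\[ \P\big(X(R)\ne0\big)\le2e^{-L/16}+6s^{-1/2}+se^{-\theta h/2}+300\theta\le4\eps\,. \]
By~\eqref{eq:pack}, $\sigma(n,k,t)\ge1-5\eps$.

For (b), set
\[ L=64k\,,\qquad s=2^{20}k^{\gamma/2}\,,\qquad r=\lceil5\log(2/\gamma)\rceil\,. \]
We will take $R=r+1$ or $R=r+2$. In both cases $R+1=O(\log(2/\gamma))$, and since $k/\eps=k^2$ we again have $\nu\ge(k/\eps)^{C'}$.
As $\log(2L)/\log s\le2/\gamma$, the opening round followed by $r$ fast rounds gives
\begin{equation}
\label{eq:b}
\P\big(0\le X(r+1)\le s\big)\ge1-2e^{-4k}-6s^{-1/2}\ge1-\tfrac12k^{-\gamma/4}\,.
\end{equation}
If $t\le k^{1-\gamma}$ we stop here. By~\eqref{eq:g} we have $g(x)\ge1-2^{20}k^{-\gamma/2}$ for $0\le x\le s$, so~\eqref{eq:pack} and~\eqref{eq:b} yield
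$\sigma(n,k,t)\ge1-O(k^{-\gamma/4})$.

For general $t$ we add one more round, in which a block with surplus $1\le x\le s$ aims at a loss of $x$ and all other blocks rest.
The variable $Z'\sim\Bin(d+x,\,x/(d+x))$ has mean $x$, mode $x$ and variance at most $x$. By Chebyshev's inequality, with probability at least $3/4$
it takes one of the at most $5\sqrt x$ integer values within $2\sqrt x$ of $x$. Hence $\P(Z'=x)\ge3/(20\sqrt s)$.
The actual loss $Z$ has the same number of trials as $Z'$ and $|\E Z-\E Z'|\le\eta$, so the two can be coupled to agree with probability at least $1-\eta$.
Thus $\P(Z=x)\ge1/(10\sqrt s)$ by~\eqref{eq:large}. Now~\eqref{eq:pack} and~\eqref{eq:b} give
\[ \sigma(n,k,t)\ge\frac{1-\eps}{20\sqrt s}=\Omega\big(k^{-\gamma/4}\big)\,, \]
which completes (b).

It remains to prove (c). Set
\[ L=32k/\eps\,,\qquad\Lambda=ek/d\,,\qquad\theta=\eps/(300\Lambda)\,, \]
and follow the opening round by $h=\lceil2\theta^{-1}\log(4kL/\eps)\rceil$ slow rounds. Then $R+1=O\big(\frac k{d\eps}\log(k/\eps)\big)$, so $\nu\ge(k/\eps)^{C'}$.
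Let $m=N^{R+1}\ge n$. Restricting a covering of $[m]$ to $[n]$ and padding its members shows that $M(n,k,t)\le M(m,k,t)$. Moreover, by~\eqref{eq:large},
\begin{equation}
\label{eq:ratio}
\binom mt\Big/\binom nt\le\big(1+\nu^{-1/3}\big)^{(R+1)t}\,(1-t/n)^{-t}\le e^{\eps}\,.
\end{equation}

To cover the $t$-subsets of $A^{R+1}$ we use Lov\'asz's bound for the greedy cover~\cite{Lovasz}, in the following form. Suppose that some $k$-sets carry
nonnegative weights of total $W$, and that each $t$-set in a family $\mathcal F$ lies in $k$-sets of total weight at least $1$. Then $\mathcal F$ can be covered by at most
$\big(1+\log\binom kt\big)W\le2kW$ of these $k$-sets.

The proportion of $k$-subsets of $A^{R+1}$ that are not transversal is at most $k^2/N$. Giving each of them weight $1/\binom{m-t}d$, we cover all
non-transversal $t$-sets with at most
\[ \frac{2k^3}N\binom mt\Big/\binom kt\le\eps\binom mt\Big/\binom kt \]
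sets. Every transversal $t$-set lies in a block $B\in\cB(R)$. If $|B|\le k$ then one $k$-set covers all $t$-subsets of $B$. If $|B|>k$ then, using equal weights on the $k$-subsets of $B$,
at most $2k\binom{|B|}t/\binom kt$ sets suffice. By~\eqref{eq:count} and $\tau\le\binom mt$,
\[ M(m,k,t)\le\Big(\eps+\E\big[g(X(R))\,1_{X(R)\le0}+2k\,1_{X(R)>0}\big]\Big)\binom mt\Big/\binom kt\,. \]
The variable inside the expectation never exceeds $2^k$. We use this bound when the event in~\eqref{eq:open} fails, and otherwise we use~\eqref{eq:g} and Lemma~\ref{lem:slow}.
The expectation is then at most
\[ 2^{k+1}e^{-L/16}+1+300\Lambda\theta+4kL\,e^{-\theta h/2}\le1+3\eps\,. \]
Together with~\eqref{eq:ratio} this gives $M(n,k,t)\le(1+O(\eps))\binom nt/\binom kt$, and the proof is complete. \qed

\end{document}
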